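\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[headings]{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}

\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\O{{\mathcal O}}
\def\mcB{{\mathcal B}}
\def\mcC{{\mathcal C}}
\def\mcU{{\mathcal U}}
\def\mcX{{\mathcal X}}
\def\eps{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

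\title[Weak approximation for quartic hypersurfaces]{Weak approximation for a positive proportion of quartic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension at least four, a positive proportion of quartic hypersurfaces over $\Q$ are shown to have rational points and to satisfy weak approximation. More precisely, weak approximation holds for almost all quartics which satisfy an explicit local condition at each place. We also prove that a general quartic hypersurface of dimension at least four over a number field satisfies weak weak approximation, and hence has the Hilbert property, over a finite extension. The proofs combine the geometry of numbers with the fibration method, applied to chains of flex lines.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Weak approximation on quartic hypersurfaces}

In 1962, Birch \cite{Bir62} established the Hasse principle for smooth quartic hypersurfaces over $\Q$ in at least $49$ variables, and Skinner \cite{Ski97} later obtained weak approximation in the same range. For the Hasse principle, the number of variables was lowered to $41$ by Browning and Heath-Brown \cite{BHB09} and to $30$ by Marmon and Vishe \cite{MV19}. A conjecture of Colliot-Th\'el\`ene \cite{CT03} predicts both properties as soon as there are five variables, since there is then no Brauer--Manin obstruction \cite[Appendix A]{PV04}. On average the Hasse principle is known in this whole range: Browning, Le Boudec, and Sawin \cite{BLBS23} proved it for almost all Fano hypersurfaces of given degree and given dimension at least three. The points they find have height bounded in terms of the coefficients. Their method therefore yields only finitely many points on each hypersurface, and leaves open both weak approximation and Zariski density. In this article we prove weak approximation for a positive proportion of quartics in six or more variables.

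We first fix some notation. Throughout, $n\geq 5$ and $N=\binom{n+4}{4}$. Let $V\cong\A^N_\Z$ be the space of quartic forms in $t_0,\dots,t_n$, let $X_F\subset\P^n$ be the zero scheme of $F\in V$, and let $\mcX\subset V\times\P^n$ be the universal hypersurface, with projection $\pr:\mcX\to V$. Densities of subsets of $V(\Z)$ are taken with respect to the largest absolute value of a coefficient, and \emph{almost all} means all outside a set of density zero. A variety $Y$ over a number field $k$ satisfies \textbf{weak approximation} if $Y(k)$ is dense in $\prod_v Y(k_v)$. This includes the Hasse principle.

\begin{theorem}\label{thm:positive}
Let $n\geq5$. The forms $F\in V(\Z)$ for which $X_F$ is smooth, has a rational point, and satisfies weak approximation have positive lower density.
\end{theorem}

The hypersurfaces in question are singled out by local conditions. Write
\[
F(x+\tau y)=F(x)+F_1(x;y)\tau+F_2(x;y)\tau^2+F_3(x;y)\tau^3+F(y)\tau^4.
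\]
We call $F\in V(\Q_v)$ \textbf{flexible} if $X_F(\Q_v)\neq\emptyset$ and, for every $y\in X_F(\Q_v)$, the system
\[
F(x)=F_1(x;y)=F_2(x;y)=0
\]
has a solution $x\in\P^n(\Q_v)$ at which its Jacobian with respect to $x$ has rank $3$. Geometrically, every local point is required to lie on a line which has contact of order at least three with $X_F$ at another point. Theorem \ref{thm:positive} follows at once from the next result.

\begin{theorem}\label{thm:main}
Let $n\geq 5$. The set of $F\in V(\Z)$ which are flexible at every place of $\Q$ has a positive density, equal to a product of local densities. For almost all $F$ in this set, $X_F$ satisfies weak approximation.
\end{theorem}

The proof has a geometric part and a counting part. The flex lines at a point $x\in X_F$ are parameterized by a quadric of dimension $n-3$, and a general one meets $X_F$ in one further point. Iterating this construction gives a tower of quadric bundles mapping to $X_F$. For general $x$ the fibration method shows that the tower satisfies weak approximation. We also show that seven steps reach every $p$-adic point of $X_F$, provided that $p$ is large and $(F,x)$ avoids a fixed subscheme of codimension two modulo $p$. This covers primes of bad reduction, so no squarefree sieve for the discriminant is needed.

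Weak approximation is thereby reduced to finding \emph{finitely many} rational points, each subject to \emph{infinitely many} local conditions. We find them with the second moment method of \cite{BLBS23} and the geometric sieve in the uniform version of Browning and Heath-Brown \cite{BHB21} (see Theorem \ref{thm:seeds}).

\begin{remark}
We do not prove weak approximation for almost all quartics. For instance, a quartic whose real locus is a strictly convex ovaloid has no real flex lines, and such quartics have positive density. Nor do we treat quartic threefolds, for which the tower consists of conic bundles.
\end{remark}

\subsection{Weak weak approximation and the Hilbert property}

A variety $Y$ over $k$ satisfies \textbf{weak weak approximation} if $Y(k)$ is non-empty and dense in $\prod_{v\notin S}Y(k_v)$ for some finite set of places $S$. For smooth geometrically integral $Y$, this implies that $Y(k)$ is Zariski dense and not thin \cite[Theorem 3.5.7]{Ser08}, so that $Y$ has the \textbf{Hilbert property}. We obtain these conclusions under weaker hypotheses. A \textbf{hyperflex line} of $X_F$ is a line meeting $X_F$ in exactly one geometric point.

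\begin{theorem}\label{thm:individual}
Let $n\geq5$. There is a dense open subset $\mcU\subset\mcX_\Q$ with the following property. If $k$ is a number field and $(F,x)\in\mcU(k)$, then $X_F$ satisfies weak weak approximation in each of the following cases:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $n\geq6$ and $k$ is totally imaginary;
\item $x$ lies on a hyperflex line defined over $k$.
\end{enumerate}
In particular, if $F\in V(k)$ lies in the dense open set $\pr(\mcU)$, then $X_F$ satisfies weak weak approximation over a finite extension of $k$.
\end{theorem}

\begin{theorem}\label{thm:wwa}
If $n\geq6$, then $X_F$ satisfies weak weak approximation for almost all $F\in V(\Z)$ such that $X_F$ is everywhere locally soluble and has a real hyperflex line. If $n=5$, the same holds for almost all $F$ such that $X_F$ has a hyperflex line over every $\Q_v$.
\end{theorem}

We now describe some related results. Harris and Tschinkel \cite{HT00} proved potential density of rational points on smooth quartic hypersurfaces of dimension at least three. For general quartics of dimension at least four, Theorem \ref{thm:individual} strengthens this to the potential Hilbert property, as predicted by Corvaja and Zannier \cite{CZ17}. Over the ground field, Massarenti \cite{Mas22} proved density and unirationality for various quartics which are singular along a linear subspace. Our hypersurfaces are smooth and need not contain a rational line.

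Taking the residual point of a flex line is a classical construction. It occurs in the work of Logan, McKinnon, and van Luijk on diagonal quartic surfaces \cite{LMvL10}, and Cheng \cite{Che25} uses lines of high contact to prove unirationality in large dimension. The strategy of deducing weak approximation from finitely many well-placed points goes back to the work of Swinnerton-Dyer on cubic surfaces \cite{SD01}, where the chord and tangent process is available.

\subsection{Organization}

In Section \ref{sec:flex} we study flex lines and their chains. Section \ref{sec:local} treats chains over local fields and constructs flexible forms at every place. Section \ref{sec:global} treats chains over number fields and contains the proof of Theorem \ref{thm:individual}. In Section \ref{sec:count} we count rational points subject to infinitely many local conditions, and in Section \ref{sec:proofs} we deduce Theorems \ref{thm:main} and \ref{thm:wwa}. An irreducibility estimate used in Section \ref{sec:flex} is proved in the appendix.

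\section{Preliminaries on flex lines}\label{sec:flex}

In this section all fields have characteristic zero, and properties such as integrality are meant geometrically. We use freely that a generically reduced complete intersection is reduced, and that a complete intersection which is regular in codimension one is normal.

\subsection{Flex lines through a point}

Let $X=X_F$. For $x,y\in X$, write $x\to y$ if $F_1(x;y)=F_2(x;y)=0$. These equations define subschemes
\[
S_x=\{y\in X: x\to y\},\qquad P_y=\{x\in X:x\to y\}.
\]
Each is cut out in $\P^n$ by three equations. Note that $x\to x$ for all $x\in X$.

In coordinates with $y=[1:0:\cdots:0]$ we have
\begin{equation}\label{eq:expand}
F=t_0^3q_1+t_0^2q_2+t_0q_3+q_4,
\end{equation}
where $q_i$ is a form of degree $i$ in $t_1,\dots,t_n$. Then $S_y$ and $P_y$ are given by
\begin{align}
S_y&:\quad q_1=q_2=t_0q_3+q_4=0,\label{eq:S}\\
P_y&:\quad q_2+3t_0q_1=q_3-3t_0^2q_1=q_4+t_0^3q_1=0.\label{eq:P}
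\end{align}
If $y$ is a smooth point, we arrange that $q_1=t_1$ and write $\bar q_i$ for the restriction of $q_i$ to $t_1=0$. In the space $\P^{n-2}$ of tangent lines at $y$, put
\[
Q_y=\{\bar q_2=0\},\qquad \Gamma_y=\{\bar q_2=\bar q_3=\bar q_4=0\}.
\]
These parameterize the flex lines at $y$ and the lines in $X$ through $y$, respectively. The residual point of a flex line is given by the morphism
\[
\sigma_y:Q_y-\Gamma_y\to S_y,\qquad u\mapsto[-\bar q_4(u):0:\bar q_3(u)u].
\]

\begin{definition}[Ordinary point]
A point $y\in X$ is \textbf{ordinary} if it is smooth, $\bar q_2$ has rank at least $3$, and $\dim\Gamma_y=n-5$. This is an open condition on $(F,y)$. We write $W_F$ for the set of points which are not ordinary.
\end{definition}

\begin{lemma}\label{lem:ordinary}
If $y$ is ordinary, then $S_y$ is integral of dimension $n-3$ and $\sigma_y$ is birational.
\end{lemma}

\begin{proof}
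The quadric $Q_y$ is integral, and $\bar q_3$ does not vanish identically on it because $\dim\Gamma_y=n-5$. By \eqref{eq:S}, the map $\sigma_y$ identifies the open subschemes $\bar q_3\neq0$ of $Q_y$ and $S_y$. The rest of $S_y$ is the cone over $\Gamma_y$. It has dimension $n-4$, so it contains no component.
\end{proof}

\subsection{Admissible forms}

\begin{proposition}\label{prop:codim}
The following loci of pairs $(F,y)$ have at least the stated codimension in $\mcX_\Q$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $y$ is smooth and $\dim\Gamma_y>n-5$: codimension $n+1$.
\item $y$ is not ordinary: codimension $3$.
\item $\dim S_y>n-3$: codimension $n$.
\item $P_y$ is not integral of dimension $n-3$: codimension $n+1$.
\item $P_y$ is not normal: codimension $2$.
\end{enumerate}
\end{proposition}

\begin{proof}
By homogeneity we may fix $y$ and use \eqref{eq:expand}. The locus $q_1=0$ is irreducible of codimension $n$. At its general point, $P_y$ is the cone over a smooth complete intersection of dimension $n-4\geq1$, and hence is integral. So in all five cases it remains to estimate the codimension among triples $(q_2,q_3,q_4)$, with $q_1=t_1$.

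Vanishing on an irreducible projective variety of dimension $d$ imposes at least $\binom{d+e}{e}$ conditions on forms of degree $e$. Hence $\bar q_2,\bar q_3$ form a regular sequence outside codimension $\min\{\binom n2,\binom n3\}\geq n+1$. In view of \eqref{eq:S}, this proves (c). For a regular sequence, the condition $\dim\Gamma_y>n-5$ has codimension at least $\binom n4$ in the space of $\bar q_4$. This proves (a) for $n\geq6$. For $n=5$ the bound is $5$ for every regular sequence, and it is $21$ for a general one, which defines an integral curve of type $(2,3)$ in $\P^3$. So (a) holds for $n=5$ as well. Since the condition that $\bar q_2$ have rank at most $2$ has codimension $\binom{n-2}{2}\geq3$, we also get (b).

Assume from now on that $\dim\Gamma_y=n-5$. The part of $P_y$ in $t_1=0$ is the cone over $\Gamma_y$, so its complement $P_y^\circ$ is dense. Setting $t_1=1$ and eliminating $t_0$ from \eqref{eq:P} gives
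\[
P^\circ_y\cong\{u\in\A^{m}: 3q_3(u)=q_2(u)^2,\ 27q_4(u)=q_2(u)^3\},\qquad m=n-1,
\]
where $q_i$ is now an arbitrary polynomial of degree at most $i$. By Proposition \ref{prop:irreducible}, this is irreducible of dimension $n-3$ outside codimension $3n-9\geq n+1$.

Next we bound the singular locus of $P_y^\circ$. The $1$-jets of $q_3$ and $q_4$ at two distinct points can be prescribed freely. Thus, for fixed $q_2$, two singular points with given linear relations between the differentials of the two equations impose $2(m+2)$ independent conditions. The points and relations depend on $2m+2$ parameters. A singular locus of dimension $s\geq1$ contains a $2s$-dimensional family of pairs of points, so it occurs only in codimension at least $2+2s$. Taking $s=n-3$ gives codimension $2n-4\geq n+1$, which proves (d).

For (e) we take $s=n-4$, and it remains to consider points $[t_0:0:u]$ with $u\in\Gamma_y$. The rows of the Jacobian of \eqref{eq:P} with respect to $t_1,\dots,t_n$ at such a point are
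\[
(\partial_1q_2+3t_0,\ \nabla\bar q_2),\qquad(\partial_1q_3-3t_0^2,\ \nabla\bar q_3),\qquad(\partial_1q_4+t_0^3,\ \nabla\bar q_4),
\]
with all derivatives evaluated at $u$. If the three vectors $\nabla\bar q_i(u)$ span a space of dimension at least $2$, these rows are dependent for at most three values of $t_0$. The locus where this rank condition fails for some $u\in\Gamma_y$ has codimension at least $3+2(n-3)-(n-2)=n-1$. Away from it, the singular points of $P_y$ in $t_1=0$ form a set of dimension at most $n-5$. This proves (e).
\end{proof}

\begin{definition}[Admissible form]
A non-zero form $F$ is \textbf{admissible} if, over an algebraic closure, it satisfies each of the following properties:
\begin{enumerate}[label=(\roman*)]
\item $\dim\Gamma_y=n-5$ for every smooth point $y\in X_F$;
\item $W_F$ has codimension at least $2$ in $X_F$;
\item $\dim S_y=n-3$ for all but finitely many $y\in X_F$;
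\item $P_y$ is integral of dimension $n-3$ for every $y\in X_F$, and normal for general $y$.
\end{enumerate}
A point $x\in X_F$ is \textbf{good} if it is ordinary and $\dim S_z=n-3$ for all $z\in S_x$.
\end{definition}

By (ii), an admissible hypersurface is normal and integral. The fibers of $\pr$ over $V-\{0\}$ have dimension $n-1$, so Proposition \ref{prop:codim} shows that the forms which are not admissible have codimension at least $2$ in $V_\Q$. If $F$ is admissible, the points which are not good form the union of $W_F$ and finitely many of the $P_z$, which has codimension at least $2$ in $X_F$.

Let $\mcB\subset\mcX_\Q$ be the closure of the constructible set of $(F,x)$ such that $F$ is not admissible or $x$ is not good. It is $\GL_{n+1}$-invariant and has codimension at least $2$. Let $\Sigma\subset V_\Q$ be the complement of $\pr(\mcX_\Q-\mcB)$. It is closed, because $\pr$ is flat over $V-\{0\}$, and it also has codimension at least $2$. We use the same letters $\mcB$ and $\Sigma$ for the closures over $\Z$.

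\subsection{Chains}

Let $Z_j\subset X^{j+1}$ be the scheme of \textbf{chains} $x_0\to x_1\to\cdots\to x_j$. Write $Z_j(x,\cdot)$, $Z_j(\cdot,y)$, and $Z_j(x,y)$ for the fibers obtained by fixing $x_0=x$, or $x_j=y$, or both.

\begin{lemma}\label{lem:chains}
Let $F$ be admissible and let $x,y\in X$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $Z_j(\cdot,y)$ is integral of dimension $j(n-3)$, and $Z_j$ is integral and normal.
\item If $x$ is good and $j\leq2$, then $Z_j(x,\cdot)$ is integral of dimension $j(n-3)$. If moreover $\dim S_z=n-3$ for all $z\in X$, this holds for every $j$.
\item $Z_2(x,y)$ is non-empty.
\item The generic fiber of $Z_3\to X\times X$ is geometrically integral of dimension $2n-8$.
\end{enumerate}
\end{lemma}

\begin{proof}
A family of subschemes of $\P^n$ which is cut out by three equations, and whose fibers all have dimension $n-3$, is flat with Cohen--Macaulay fibers. If the base and the generic fiber are integral, so is the total space. If in addition the base and the generic fiber are normal and all fibers are reduced, then the total space is normal by Serre's criterion.

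Apply this inductively to the map forgetting $x_0$, whose fibers are the $P_{x_1}$. The constant chains show that $x_1$ dominates $X$ on $Z_j$, so we obtain (i). For (ii), apply it to the map forgetting $x_j$. The scheme $Z_{j-1}(x,\cdot)$ contains the constant chain, so its general chain ends at an ordinary point, and the generic fiber is integral by Lemma \ref{lem:ordinary}. Part (iii) holds because $Z_2(x,y)$ is cut out by two equations in $P_y$, which has dimension $n-3\geq2$.

For (iv) we use the connectedness theorem \cite[Theorem 3.3.3]{Laz04}: if $Y$ is a complete irreducible variety and $f:Y\to\P^r$ is a morphism, then the preimage of any linear space of codimension less than $\dim f(Y)$ is connected. By (i) and (iii), the variety $Z_2(\cdot,y)$ is irreducible and its first coordinate maps it onto $X$. The set $Z_3(x,y)$ is the preimage of $F_1(x;\cdot)^2=F_2(x;\cdot)=0$, which is a linear section of codimension at most $2$ in the quadratic Veronese embedding. So every fiber of $Z_3\to X\times X$ is non-empty and connected. The generic fiber is geometrically normal by (i), and is therefore geometrically integral. Its dimension is $3(n-3)-(n-1)=2n-8$.
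\end{proof}

We now fix the two ends $x_0,x_7$ of a chain of length seven. The twenty equations for $x_1,\dots,x_6$ fall into five blocks:
\[
x_1\in S_{x_0},\qquad x_2\in S_{x_1},\qquad x_6\in P_{x_7},\qquad x_5\in P_{x_6},\qquad (x_3,x_4)\in Z_3(x_2,x_5).
\]
The first four consist of three equations each, and the last of eight. In the universal scheme of chains over $\Z$, let $\mcC$ be the open subscheme where each block has Jacobian of full rank with respect to the variables on its left. The morphism
\begin{equation}\label{eq:ends}
\mcC\to\mcX\times_V\mcX,\qquad (F,x_0,\dots,x_7)\mapsto(F,x_0,x_7)
\end{equation}
is a composite of smooth morphisms, hence smooth. Write $C_F(x,y)$ for its fibers.

\begin{proposition}\label{prop:seven}
If $F$ is admissible and $x$ is good, then $C_F(x,y)$ is non-empty and geometrically integral for every $y\in X_F$, including the singular points.
\end{proposition}

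\begin{proof}
The rank conditions for the first four blocks define open subsets $Z'\subset Z_2(x,\cdot)$ and $Z''\subset Z_2(\cdot,y)$. They are non-empty, since every $P_z$, and every $S_z$ with $z$ ordinary, is a reduced complete intersection. By Lemma \ref{lem:chains}, they are integral and $(x_2,x_5):Z'\times Z''\to X\times X$ is dominant. The map $C_F(x,y)\to Z'\times Z''$ is smooth. Its generic fiber is a base change of the smooth locus of the generic fiber in Lemma \ref{lem:chains}(iv), so it is non-empty and geometrically integral.
\end{proof}

\section{Chains over local fields}\label{sec:local}

In this section we study which local points can be reached by chains. For a completion $k_v$ of a number field and $(F,x)\in\mcX(k_v)$, put
\[
R_v(F,x)=\{y\in X_F(k_v): C_F(x,y)(k_v)\neq\emptyset\}.
\]
As \eqref{eq:ends} is smooth, the condition $y\in R_v(F,x)$ is open in $(\mcX\times_V\mcX)(k_v)$.

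\subsection{Large primes}

\begin{proposition}\label{prop:large}
There is a $p_0$, depending only on $n$, such that the following hold for all primes $p>p_0$ and all $F\in V(\Z_p)$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $(F,x)\in(\mcX-\mcB)(\Z_p)$, then $R_p(F,x)=X_F(\Q_p)$.
\item If $F\in(V-\Sigma)(\Z_p)$, then such an $x$ exists, and $F$ is flexible.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the following assertions: if $(F,x)\notin\mcB$, then $x$ is smooth and every $C_F(x,y)$ is geometrically integral; if $F\notin\Sigma$, then $X_F-\mcB$ is geometrically integral and every $P_y$ is geometrically integral of dimension $n-3$. The loci where they fail are constructible subsets of schemes of finite type over $\Z$, and they have no points of characteristic zero. So the assertions hold in all large characteristics.

By the Lang--Weil estimate \cite{LW54}, which is uniform in families of finite type, each of these geometrically integral varieties has a smooth $\F_p$-point once $p$ is large. Both parts now follow from Hensel's lemma, since $X_F(\Q_p)=X_F(\Z_p)$.
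\end{proof}

\subsection{Flexible forms at every place}

\begin{proposition}\label{prop:flexible}
For every place $v$ of $\Q$, the flexible forms are a non-empty open semi-algebraic subset of $V(\Q_v)$, stable under scaling.
\end{proposition}

\begin{proof}
Openness follows from the implicit function theorem and the compactness of $\P^n(\Q_v)$, and semi-algebraicity from quantifier elimination. It remains to give examples. At finite places we use the following observation. Let $L/K$ be a separable quartic field extension generated by $\alpha$, and let $a\in L^\times$. The derivative of $x\mapsto\Nm(x+\tau a)$ at $x=\alpha a$, in the direction $\xi$, is $\Nm(a)\Phi_\alpha(\xi/a)$, where
\[
\Phi_\alpha(\eta)=\Nm(\alpha+\tau)\Tr\left(\frac{\eta}{\alpha+\tau}\right).
\]
By Lagrange interpolation, $\Phi_\alpha$ is an isomorphism from $L$ onto the polynomials in $K[\tau]$ of degree at most $3$.

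\emph{The case $v=p$ and $n\geq7$.} Write $n+1=4r+e$ with $r\geq2$ and $0\leq e\leq3$. Let $L/\Q_p$ be unramified of degree $4$, and put
\[
F=\Nm(a_1)+\cdots+\Nm(a_r)+p\Nm(z),
\]
where $a_j\in\O_L$ and $z$ lies in a direct summand of $\O_L$ of rank $e$. The norm of a finite field extension is surjective, so $F$ has a smooth zero modulo $p$, and hence $X_F(\Q_p)\ne\emptyset$. If $y=(a_1,\dots,a_r,z)$ is a primitive zero, then some $a_j$ is a unit, since otherwise $F(y)$ would have valuation $1$. Let $\alpha$ generate $\F_{p^4}$, and put $x=(\alpha a_1,\dots,\alpha a_r,0)$ modulo $p$. Then $F(x+\tau y)\equiv\Nm(\alpha+\tau)F(y)\equiv0$. By the observation, the Jacobian of $F,F_1,F_2$ in the $j$-th group of variables has rank $3$. Hensel's lemma shows that $F$ is flexible.

\emph{The case $v=p$ and $n\in\{5,6\}$.} Let $L=\Q_p(\theta)$ with $\theta^4=p$, and let $H\subset L$ be the space of elements of trace zero. Put $\Lambda=H\oplus H$ if $n=5$ and $\Lambda=H\oplus L$ if $n=6$. Define $F(a,b)=\Nm(a)+p\Nm(b)$ on $\Lambda$. It vanishes at $(\theta^2,\theta)$.

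Let $y=(a,b)$ be any non-trivial zero, so that $ab\ne0$ and $\Nm(a/b)=-p$. The space $D=\{\alpha\in L:\alpha y\in\Lambda\}$ contains $1$ and has dimension $2$ or $3$. We claim that it contains a generator $\alpha$ of $L$. Otherwise $n=5$ and $D$ is a quadratic subfield. Then $a$ and $b$ lie in the orthogonal complement of $D$ for the trace form, which is a one-dimensional $D$-vector space. Hence $a/b\in D$, and $\Nm(a/b)$ is a square in $\Q_p$. This is a contradiction.

For $x=\alpha y$ we have $F(x+\tau y)=0$, and the derivative of this polynomial in the direction $(\xi_1,\xi_2)\in\Lambda$ is $\Nm(a)\Phi_\alpha(\xi_1/a-\xi_2/b)$. This linear map on $\Lambda$ has kernel $Dy$, so its image contains three linearly independent polynomials. Their Wronskian is non-zero at some $c\in\Q_p$. The Jacobian of $F,F_1,F_2$ then has rank $3$ at $x+cy$, as required.

\emph{The case $v=\infty$.} Start with the product of a definite quadratic form and one of signature $(3,n-2)$. Its real locus is non-empty and smooth, and at each real point $\pm\bar q_2$ has signature $(2,n-3)$. These properties persist for a nearby admissible form $F$. Let $y\in X_F(\R)$. For $w\in S^{n-1}$ and $s>0$, the equations \eqref{eq:P} at the point $[1:sw]$ are equivalent to
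\[
3q_1(w)+sq_2(w)=0,\qquad q_2(w)+sq_3(w)=0,\qquad q_3(w)+3sq_4(w)=0.
\]
At $s=0$ the first two cut out transversally a manifold $M_0\cong S^1\times S^{n-4}$, which is connected. For small $\delta$, their solutions with $0<s<\delta$ therefore form a connected manifold $M$ of dimension $n-2$. Since $\dim\Gamma_y=n-5$, the odd function $q_3$ is not identically zero on $M_0$. So the third expression takes both signs on $M$. Its zero set disconnects $M$, and thus has dimension at least $n-3$. Hence $P_y(\R)$ is Zariski dense in the integral scheme $P_y$, and it contains a smooth point.
\end{proof}

\section{Chains over number fields}\label{sec:global}

In this section $k$ is a number field. Recall that weak approximation is a birational invariant of smooth geometrically integral varieties, by the implicit function theorem.

\subsection{Fibrations over a quadric}

The next lemma is a case of the fibration method (see \cite{Sko90}). The use of a conic to avoid a subset of codimension two adapts \cite[Lemma 1.8]{HW16}, as suggested in \cite[\S1]{BHB21}.

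\begin{lemma}\label{lem:fibration}
Let $Q$ be a smooth projective quadric of dimension at least $2$ over $k$, let $T\subset Q$ be closed of codimension at least $2$, and let $f:Y\to Q-T$ be smooth and surjective with geometrically integral fibers. Suppose that the fibers above the $k$-points of a dense open set $Q'\subset Q-T$ satisfy weak approximation. Then so does $Y$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is everywhere locally soluble. Let non-empty open subsets of $Y(k_v)$ be given for $v$ in a finite set $S$, and let $D_v\subset Q(k_v)$ be their images, which are open. For $v\notin S$ put $D_v=(Q-T)(\O_v)$, with respect to fixed integral models. After enlarging $S$, Lang--Weil and Hensel's lemma show that $\emptyset\neq D_v\subset f(Y(k_v))$ for all $v\notin S$. It suffices to find $u\in Q'(k)$ lying in every $D_v$, and then to approximate in the fiber above $u$.

The quadric $Q$ satisfies weak approximation. Choose $u_1\in Q'(k)$ lying in $D_v$ for $v\in S$. It lies in $D_v$ for all $v$ outside some finite set $S_1$. Choose $u_2\in(Q-T)(k)$ lying in $D_v$ for $v\in S_1$, and not on the tangent hyperplane at $u_1$. The planes through $u_1$ and $u_2$ form a projective space of dimension $\dim Q-1>\dim T$. So a general one cuts out a smooth conic $C\cong\P^1_k$ which is disjoint from $T$. Then $C(k_v)\subset D_v$ for all but finitely many $v$, and every $D_v$ contains $u_1$ or $u_2$. Weak approximation on $C$ gives the desired $u$.
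\end{proof}

\subsection{Weak approximation for chains}

By Proposition \ref{prop:codim}(c), there is a dense open set $V^\circ\subset V_\Q-\Sigma$, stable under scaling, such that for $F\in V^\circ$ we have $\dim S_z=n-3$ for all $z\in X_F$, and $Q_z$ is smooth for some $z$. For such $F$ every ordinary point is good, and $X_F$ is smooth by \eqref{eq:S}. Define
\[
\mcU=\{(F,x): F\in V^\circ,\ x\text{ is ordinary},\ Q_x\text{ is smooth},\ \dim(S_x\cap W_F)\leq n-5\}.
\]
This is open in $\mcX_\Q$, by semicontinuity of fiber dimension. It meets $X_F$ for every $F\in V^\circ$. Indeed, the pairs $x\to z$ with $z\in W_F$ form a set of dimension at most $2(n-3)$, whose fiber above a general $x$ has dimension at most $n-5$.

\begin{theorem}\label{thm:criterion}
Let $(F,x)\in\mcU(k)$. Then the closure of $X_F(k)$ in $\prod_vX_F(k_v)$ contains $\prod_vR_v(F,x)$.
\end{theorem}

\begin{proof}
Let $Y_1$ be the variety of pairs $(z,u)$, where $z\in X_F$ is ordinary, $u\notin\Gamma_z$ is a smooth point of $Q_z$, and $\sigma_z(u)$ is ordinary. The projection $Y_1\to X_F-W_F$ is smooth with geometrically integral fibers. These fibers are non-empty, because $\sigma_z$ dominates $S_z$ and $S_z$ contains the ordinary point $z$. Let $Y_j$ be the variety of sequences $(z_0,u_0),\dots,(z_{j-1},u_{j-1})$ in $Y_1$ with $z_{i+1}=\sigma_{z_i}(u_i)$. Then $z_0:Y_j\to X_F-W_F$ is smooth and surjective, and its fibers $Y_j(z)$ are geometrically integral of dimension $j(n-3)$. Let $Y_0(z)$ be a point.

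We show by induction on $j$ that $Y_j(x)$ satisfies weak approximation for every $x$ with $(F,x)\in\mcU(k)$. Put $T=\Gamma_x\cup\sigma_x^{-1}(W_F)\subset Q_x$. The map $\sigma_x$ is injective away from $\sigma_x^{-1}(x)$, and $x\notin W_F$. So $\dim T\leq n-5=\dim Q_x-2$. The map $u_0:Y_j(x)\to Q_x-T$ is smooth with fibers $Y_{j-1}(\sigma_x(u))$. Since $\sigma_x$ dominates $S_x$, which contains $x$, we have $(F,\sigma_x(u))\in\mcU$ for general $u$. Lemma \ref{lem:fibration} completes the induction.

The natural map $Y_7(x)\to Z_7(x,\cdot)$ is injective on the dense open set where consecutive points of the chain are distinct. By Lemma \ref{lem:chains}(ii), it is birational. The open subscheme $C_F(x,\cdot)=\mcC\cap Z_7(x,\cdot)$ is non-empty by Proposition \ref{prop:seven}, and it is smooth. Hence it satisfies weak approximation. The theorem follows by applying the map $x_7:C_F(x,\cdot)\to X_F$.
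\end{proof}

\begin{lemma}\label{lem:nonempty}
Let $(F,x)\in\mcU(k_v)$. Then $R_v(F,x)\neq\emptyset$ if $v$ is complex, or if $v$ is finite and $n\geq6$, or if $x$ lies on a hyperflex line over $k_v$.
\end{lemma}

\begin{proof}
As above, $C_F(x,\cdot)$ is birational to the smooth variety $Y_7(x)$, so it suffices to find a $k_v$-point of the latter. In the first two cases, every smooth quadric in $\P^{n-2}$ has a Zariski dense set of $k_v$-points. We may therefore choose the $u_i$ successively, keeping $(F,z_i)$ in $\mcU$. In the third case, the hyperflex line is a point $u$ with $\sigma_x(u)=x$, and we take the constant sequence $(x,u),\dots,(x,u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:individual}]
In both cases, every $R_v(F,x)$ is non-empty by Lemma \ref{lem:nonempty}. The map $C_F(x,\cdot)\to X_F$ is smooth and surjective with geometrically integral fibers, and $X_F$ is proper. Spreading out, Lang--Weil, and Hensel's lemma give $R_v(F,x)=X_F(k_v)$ for all but finitely many $v$. Now apply Theorem \ref{thm:criterion}. For the last assertion, note that every ordinary point $x$ lies on a hyperflex line over $\overline k$, because the locus $\bar q_2=\bar q_3=0$ has larger dimension than $\Gamma_x$.
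\end{proof}

\section{Counting points with infinitely many local conditions}\label{sec:count}

In this section we find the starting points of our chains. Let $S$ be a finite set of places of $\Q$ containing $\infty$ and all primes $p\leq p_0$. For $v\in S$, let $O_v\subset\mcU(\Q_v)$ be open and let $T_v\subset\pr(O_v)$ be compact. For $p\notin S$, put $O_p=(\mcX-\mcB)(\Z_p)$ and $T_p=\pr(O_p)$, which is also compact.

\subsection{Local densities}

\begin{theorem}\label{thm:seeds}
Consider the forms $F\in V(\Z)$ such that $F/A\in T_\infty$ and $F\in T_p$ for all primes $p$. As $A\to\infty$, all but $o(A^N)$ of them have a point $x\in X_F(\Q)$ such that $(F/A,x)\in O_\infty$ and $(F,x)\in O_p$ for all primes $p$.
\end{theorem}

The proof occupies the rest of the section. We may assume that $T_p\subset V(\Z_p)$. Fix $0<\eps<1$ and a finite set of places $S'\supset S$ with $\sum_{p\notin S'}p^{-2}\leq\eps$.

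Let $v\in S'$ and $G_v\in T_v$. Choose a vector $\xi_v$ with $(G_v,[\xi_v])\in O_v$, primitive if $v$ is finite. Then $\nabla G_v(\xi_v)\neq0$. We choose a weight $w_v:\Q_v^{n+1}\to[0,1]$ supported near $\xi_v$, a neighborhood $N_v$ of $G_v$, and a constant $s_v>0$, with two properties. First, $(F,[x])\in O_v$ whenever $F\in N_v$, $w_v(x)\neq0$, and $F(x)=0$. Second, for all $F\in N_v$ and all $\delta$ below a fixed bound,
\begin{equation}\label{eq:window}
s_v\leq\frac{1}{\operatorname{vol}\{t\in\Q_v:|t|_v\leq\delta\}}\int_{|F(x)|_v\leq\delta}w_v(x)\,dx\leq(1+\eps_v)s_v,
\end{equation}
where $\eps_\infty=\eps$ and $\eps_p=0$.

For $v=\infty$, the implicit function theorem shows that any smooth bump function with sufficiently small support will do. We take its support inside an open half-space. For $v=p$, let $e$ be the valuation of $\nabla G_p(\xi_p)$, and let $w_p$ be the indicator function of $\xi_p+p^h\Z_p^{n+1}$ with $h>e$ large. If $F\equiv G_p\bmod p^{h+e}$, then $p^{-h-e}F(\xi_p+p^hz)$ is an integral polynomial in $z$ whose reduction is non-constant of degree one. It therefore sends Haar measure to Haar measure, which gives \eqref{eq:window}.

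A \textbf{cell} consists of such a choice for each $v\in S'$, together with:
\begin{itemize}
\item a smooth function $\phi\geq0$ of integral $1$, with compact support in $N_\infty$;
\item a class $G\bmod M$ in $V(\Z)$, where $M$ is composed of primes in $S'$ and $G+MV(\Z_p)\subset N_p$ for all $p\in S'$.
\end{itemize}
Fix a cell. Implied constants may depend on it until the last subsection. Choose $F\in G+MV(\Z)$ at random, with probability proportional to $\phi(F/A)$. The local analogues of this distribution are $\mu_\infty=\phi(F)\,dF$ and the uniform probability measures $\mu_p$ on $G+MV(\Z_p)$.

For a non-zero vector $x$, let $\rho_v(x)$ be the density at $0$ of the distribution of $F(x)$ under $\mu_v$. For linearly independent $x,x'$, define $\rho_v(x,x')$ likewise from the pair $(F(x),F(x'))$. For $v\in S'$ we have
\begin{equation}\label{eq:integrals}
\int w_v(x)\rho_v(x)\,dx\geq s_v,\qquad\iint w_v(x)w_v(x')\rho_v(x,x')\,dx\,dx'\leq(1+\eps_v)^2s_v^2.
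\end{equation}
To see this, integrate \eqref{eq:window} and its square against $\mu_v$ and let $\delta\to0$. Use bounded convergence for the first inequality and Fatou's lemma for the second.

\subsection{Geometry of numbers}

Put $B=(A\log A)^{1/2}$ and
\[
w(x)=w_\infty(x/B)\prod_{p\in S'}w_p(x).
\]
Let $\Xi$ be the set of primitive $x\in\Z^{n+1}$ with $w(x)\neq0$ which are not orthogonal to any non-zero integer vector of length at most $\log B$. The last condition removes only $O(B^n(\log B)^{n+1})$ vectors. Distinct $x,x'\in\Xi$ are linearly independent. Let $g$ be the greatest common divisor of the coordinates of $x\wedge x'$. Then $\Delta=|x\wedge x'|/g$ is the determinant of the primitive rank two lattice containing $x$ and $x'$.

\begin{lemma}\label{lem:lattice}
Uniformly for distinct $x,x'\in\Xi$, as $A\to\infty$,
\begin{align*}
\Prob(F(x)=0)&=\frac{\rho_\infty(x/B)+o(1)}{AB^4}\prod_p\rho_p(x),\\
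\Prob(F(x)=F(x')=0)&=\frac{\rho_\infty(x/B,x'/B)+o(B^2/|x\wedge x'|)}{A^2B^8}\prod_p\rho_p(x,x')\ll\frac{1}{A^2B^6\Delta}.
\end{align*}
For $p\notin S'$ we have $\rho_p(x)=1$ and $\rho_p(x,x')=|g|_p^{-1}$.
\end{lemma}

\begin{proof}
Let $\Lambda_x$ and $\Lambda_{x,x'}$ be the lattices of integral quartic forms vanishing at $x$, and at both $x$ and $x'$. By Minkowski's second theorem and the definition of $\Xi$, the linear forms vanishing at $x$ are spanned over $\Q$ by integral forms $\ell$ of length $O(B/\log B)$. The same holds for $x'$, with forms $\ell'$. The space $\Lambda_x\otimes\Q$ is spanned by the $\ell$ times cubic monomials, and $\Lambda_{x,x'}\otimes\Q$ by the $\ell\ell'$ times quadratic monomials; one checks this when $x,x'$ are coordinate vectors. So both lattices have bases of length $O(B^2/(\log B)^2)=o(A)$.

We treat the second formula, the first being similar. Let $\operatorname{ev}(F)=(F(x),F(x'))$. After a unimodular change of coordinates, $x=(1,0,\dots,0)$ and $x'=(a,g,0,\dots,0)$ with $\gcd(a,g)=1$. Hence $\operatorname{ev}(V(\Z))$ is generated by $(1,a^4)$ and $(0,g)$, and has index $g$ in $\Z^2$. It follows that $\det\Lambda_{x,x'}=J/g$, where $J\asymp B^6|x\wedge x'|$ is the norm of the exterior product of the two evaluation functionals.

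If $\operatorname{ev}(G)\notin M\operatorname{ev}(V(\Z))$, then the probability and $\prod_p\rho_p(x,x')$ both vanish. Otherwise $\prod_p\rho_p(x,x')=M^2g$, and the forms being counted are a coset of $M\Lambda_{x,x'}$. This lattice has a fundamental domain of diameter $o(A)$. Comparing sums with integrals, we find that the probability is
\[
\frac{M^2g}{A^2J}\left(\int_{\ker(\operatorname{ev})\otimes\R}\phi+o(1)\right).
\]
The integral divided by $J$ equals $\rho_\infty(x,x')=B^{-8}\rho_\infty(x/B,x'/B)$. This gives the formula and the upper bound.
\end{proof}

Define the counting function
\[
\nu(F)=\sum_{x\in\Xi,\ F(x)=0}w(x).
\]

\begin{proposition}\label{prop:moments}
We have $\E\nu\asymp B^{n-3}/A\to\infty$, and
\[
\limsup_{A\to\infty}\frac{\E(\nu^2)}{(\E\nu)^2}\leq(1+\eps)^2\prod_{p\notin S'}(1+2p^{1-n}).
\]
\end{proposition}

\begin{proof}
Summing the first formula of Lemma \ref{lem:lattice} over $\Xi$ gives
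\begin{equation}\label{eq:first}
\E\nu\sim\frac{B^{n-3}}{A}\prod_{p\notin S'}(1-p^{-n-1})\prod_{v\in S'}\int w_v(x)\rho_v(x)\,dx.
\end{equation}
As $n\geq5$, we have $B^{n-3}/A\geq\log A$. So the pairs $x=x'$, which contribute at most $\E\nu$ to $\E(\nu^2)$, are negligible.

Fix $K\geq1$. By a theorem of Schmidt \cite{Sch68}, $\Z^{n+1}$ has $O(D^{n+1})$ primitive rank two sublattices with determinant in $(D/2,D]$. If such a lattice contains two independent vectors of length $O(B)$, then it contains $O(B^2/D)$ vectors of that length. By Lemma \ref{lem:lattice}, the pairs with $\Delta\leq B^2/K$ therefore contribute
\[
\ll\sum_{\substack{D\ll B^2/K\\ D\text{ dyadic}}}\frac{D^{n+1}(B^2/D)^2}{A^2B^6D}\ll K^{2-n}\frac{B^{2n-6}}{A^2}.
\]

The remaining pairs satisfy $|x\wedge x'|\geq B^2/K$ and $g\leq K'$, for some $K'\geq K$ which is independent of $A$ and exceeds every prime in $S'$. For these pairs, $\rho_p(x,x')=1$ when $p>K'$. To get an upper bound, we keep only the condition $|x\wedge x'|\geq B^2/K$ and, for $p\leq K'$, the conditions that $x,x'$ are non-zero modulo $p$ and $|g|_p^{-1}\leq K'$. Up to a negligible error, the summand is then $A^{-2}B^{-8}$ times a bounded Riemann integrable function of $(x/B,x'/B)$, times a periodic function of $(x,x')$. So the sum is at most $B^{2n-6}A^{-2}$ times the product of the local integrals at $\infty$ and the primes $p\leq K'$, up to $o(B^{2n-6}A^{-2})$.

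For $v\in S'$ the local integral is bounded by \eqref{eq:integrals}. For $p\notin S'$, two random primitive vectors in $\Z_p^{n+1}$ have $p^j\mid g$ with probability $1/\#\P^n(\Z/p^j\Z)\leq p^{-jn}$. So the local integral is at most
\[
(1-p^{-n-1})^2\Bigl(1+\sum_{j\geq1}p^{j-jn}\Bigr)\leq(1-p^{-n-1})^2(1+2p^{1-n}).
\]
Divide by the square of \eqref{eq:first}, use \eqref{eq:integrals}, and let $A$ and then $K$ tend to infinity.
\end{proof}

\subsection{The geometric sieve}

We use the following uniform version of Ekedahl's sieve.

\begin{lemma}[{\cite[Lemma 2.1]{BHB21}}]\label{lem:BHB}
Let $B_1,\dots,B_r,H,P\geq2$ and put $\Pi=B_1\cdots B_r$. Let $f_1,f_2\in\Z[z_1,\dots,z_r]$ have no common factor, degree at most $d$, and coefficients at most $H$ in absolute value. The number of $z\in\Z^r$ with $|z_i|\leq B_i$ for which $f_1(z)$ and $f_2(z)$ are both divisible by some prime $p>P$ is
\[
O_{d,r}\left(\frac{\Pi\log(\Pi H)}{P\log P}+\frac{\Pi\log(\Pi H)}{\min_iB_i}\right).
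\]
\end{lemma}

Let $\nu'(F)$ be the contribution to $\nu(F)$ of those $x$ for which $(F,x)$ reduces into $\mcB$ modulo some prime $p\notin S'$.

\begin{proposition}\label{prop:sieve}
We have $\limsup_{A\to\infty}\E\nu'/\E\nu\leq c\,\eps$, where $c$ depends only on $n$.
\end{proposition}

\begin{proof}
Let $\mcB_0\subset\A_\Z^{N-1}$ be the fiber of $\mcB$ above $[1:0:\cdots:0]$. By homogeneity, it has codimension at least $2$ over $\Q$. So $\#\mcB_0(\F_p)\leq cp^{N-3}$ for all $p$, and there are two integral polynomials without a common factor which vanish on $\mcB_0(\F_p)$ for all large $p$. Each $x\in\Xi$ is the first column of a unimodular matrix with entries $O(B)$, and this matrix identifies the fiber of $\mcB$ above $x$ with $\mcB_0$.

For a fixed $p\notin S'$, apply the proof of Lemma \ref{lem:lattice} to cosets of $pM\Lambda_x$. It shows that the forms counted are equidistributed in $\Lambda_x/p\Lambda_x$. Hence $p$ contributes at most $(cp^{-2}+o(1))\E\nu$ to $\E\nu'$.

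It remains to bound the contribution of the primes above a large constant $P$. Choose a reduced basis $b_1,\dots,b_{N-1}$ of $\Lambda_x$. Then $|b_i|\ll B$ and $\prod|b_i|\asymp B^4$, and the forms $\sum z_ib_i$ of size $O(A)$ satisfy $|z_i|\ll A/|b_i|$. This is a box of volume $\Pi\asymp A^{N-1}/B^4$, all of whose sides exceed $A^{1/3}$. A prime $p\leq A^{1/3}$ accounts for $O(\Pi p^{-2})$ of its points. In the coordinates $z_i$, our two polynomials still have no common factor, and their coefficients are $A^{O(1)}$. By Lemma \ref{lem:BHB}, the primes $p>A^{1/3}$ together account for $O(\Pi A^{-1/3}\log A)$ points. Summing over $x$, we see that the primes $p>P$ contribute $O(P^{-1}+A^{-1/3}\log A)\,\E\nu$. Let $A$ and then $P$ tend to infinity.
\end{proof}

\subsection{Summing over cells}

\begin{proof}[Proof of Theorem \ref{thm:seeds}]
If $\nu(F)>\nu'(F)$, then $F$ has a point of the required kind. By Propositions \ref{prop:moments} and \ref{prop:sieve} and the inequalities of Chebyshev and Markov, the events $\nu\leq\frac12\E\nu$ and $\nu'\geq\frac12\E\nu$ have probability $O(\eps)$ for large $A$. Here the implied constant depends only on $n$.

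Cover each $T_v$, for $v\in S'$, by finitely many of the neighborhoods $N_v$. Choose smooth functions $\phi_i\geq0$ subordinate to the cover of $T_\infty$, supported within distance $1$ of $T_\infty$, whose sum is at most $1$ everywhere and equal to $1$ on $T_\infty$. Choose $M$ such that, for each $p\in S'$, every class modulo $M$ which meets $T_p$ lies in one of the $N_p$. The normalized $\phi_i$, together with the classes which meet all of these $T_p$, give finitely many cells. Summing over them, the number of exceptional forms is at most
\[
O(\eps)\sum_i\sum_{F\in V(\Z)}\phi_i(F/A)=O(\eps A^N)
\]
for large $A$, with an implied constant depending only on $n$ and $T_\infty$. As $\eps$ was arbitrary, the theorem follows.
\end{proof}

\section{Counting quartic hypersurfaces with weak approximation}\label{sec:proofs}

We now combine the previous three sections. By the geometric sieve \cite[Lemma 21]{PS99}, the upper density of
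\begin{equation}\label{eq:tail}
\{F\in V(\Z): F\bmod p\in\Sigma(\F_p)\text{ for some prime }p>P\}
\end{equation}
tends to $0$ as $P\to\infty$. We also use \cite[Lemma 20]{PS99}. It states that a set of local conditions, whose real condition is a cone, has the expected product density, provided that all boundaries have measure zero and the upper density of vectors failing a condition at some $p>P$ tends to $0$.

\subsection{Weak approximation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:flexible}, the flexible forms at each place have positive measure and boundary of measure zero. By Proposition \ref{prop:large}(ii), a form which is not flexible at $p>p_0$ reduces into $\Sigma$, so the local density at $p$ is $1-O(p^{-2})$. The first assertion now follows from \eqref{eq:tail} and \cite[Lemma 20]{PS99}.

For the second assertion, fix $\eps>0$. Choose $P\geq p_0$ such that \eqref{eq:tail} has upper density less than $\eps$, and let $S$ consist of $\infty$ and the primes up to $P$. For $v\in S$ choose compact sets $K_v\subset V^\circ(\Q_v)$ of flexible forms. We take them so large that, for large $A$, all but $\eps A^N$ of the everywhere flexible $F$ with coefficients in $[-A,A]$ satisfy $F/A\in K_\infty$ and $F\in K_p$ for all $p\in S$. In what follows we identify $F$ with $F/A$ at the real place; this changes neither $\mcU$ nor $R_\infty$.

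Let $v\in S$, $F\in K_v$, and $y\in X_F(\Q_v)$. Applying the definition of flexibility seven times produces a smooth $\Q_v$-point of $Z_7(\cdot,y)$. This variety is geometrically integral by Lemma \ref{lem:chains}(i), so its $\Q_v$-points are Zariski dense. By Proposition \ref{prop:seven}, the chains which lie in $\mcC$ and start in $\mcU$ form a non-empty open subset of it. Hence there is an $x$ with $(F,x)\in\mcU(\Q_v)$ and $y\in R_v(F,x)$.

The last condition is open, and $\pr$ is smooth on $\mcU$. So there are an open neighborhood $O\subset\mcU(\Q_v)$ of $(F,x)$ and a compact neighborhood $O'\subset\mcX(\Q_v)$ of $(F,y)$ such that $\pr(O')\subset\pr(O)$ and
\begin{equation}\label{eq:reach}
(F',x')\in O,\quad(F',y')\in O'\quad\Longrightarrow\quad y'\in R_v(F',x').
\end{equation}
Since $\pr^{-1}(K_v)\subset\mcX(\Q_v)$ is compact, there are finitely many such pairs $(O_{v,i},O'_{v,i})$ for which the $O'_{v,i}$ cover it. For each of the finitely many tuples $(i_v)_{v\in S}$, apply Theorem \ref{thm:seeds} with $O_v=O_{v,i_v}$ and $T_v=\pr(O'_{v,i_v})$. In total this excludes $o(A^N)$ forms.

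Let $F\in V(\Z)$ lie in every $K_v$, and suppose that it has not been excluded and is not in the set \eqref{eq:tail}. Let $(y_v)\in\prod_vX_F(\Q_v)$. For $v\in S$, choose $i_v$ with $(F,y_v)\in O'_{v,i_v}$. Then $F\in T_v$ for $v\in S$, and $F\in T_p$ for $p\notin S$ by Proposition \ref{prop:large}(ii). So there is an $x\in X_F(\Q)$ with $(F,x)\in O_{v,i_v}$ for $v\in S$, and $(F,x)\in(\mcX-\mcB)(\Z_p)$ for $p\notin S$. In particular $(F,x)\in\mcU(\Q)$. By \eqref{eq:reach} and Proposition \ref{prop:large}(i), we have $y_v\in R_v(F,x)$ for every $v$. Theorem \ref{thm:criterion} shows that $(y_v)$ lies in the closure of $X_F(\Q)$.

Thus $X_F$ satisfies weak approximation. The everywhere flexible forms for which it fails have upper density $O(\eps)$, and $\eps$ was arbitrary.
\end{proof}

\subsection{Weak weak approximation}

\begin{proof}[Proof of Theorem \ref{thm:wwa}]
Let $O_v^*$ be the set of $(F,x)\in\mcU(\Q_v)$ with $R_v(F,x)\neq\emptyset$. Both $O_v^*$ and $\pr(O_v^*)$ are open and semi-algebraic. We claim that, outside a proper closed subset of $V$, every form satisfying the hypotheses lies in $\pr(O_v^*)$ for all $v$.

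If $v$ is finite and $n\geq6$, this follows from Lemma \ref{lem:nonempty}, since $X_F(\Q_v)$ is Zariski dense for locally soluble $F\in V^\circ$. In the other cases, consider the triples $(F,x,\ell)$ with $\ell$ a hyperflex line at $x$. They form an open subset of a vector bundle over the variety of pointed lines, and hence a smooth irreducible variety. The triples with $(F,x)\in\mcU$ form a dense open subset. So for general $F$, the fiber above $F$ is smooth and this subset is dense in it. If $X_F$ has a hyperflex line over $\Q_v$, it therefore has one at a point of $\mcU$. Lemma \ref{lem:nonempty} now proves the claim.

Choose $S$ as in the previous proof. For $v\in S$ take $O_v=O_v^*$, and let $T_v\subset\pr(O_v^*)$ be a sufficiently large compact set. By Theorem \ref{thm:seeds} and Proposition \ref{prop:large}, outside a set of upper density $O(\eps)$, every $F$ satisfying the hypotheses has a point $x$ with $(F,x)\in\mcU(\Q)$ such that $R_v(F,x)\neq\emptyset$ for $v\in S$ and $R_p(F,x)=X_F(\Q_p)$ for $p\notin S$. By Theorem \ref{thm:criterion}, $X_F(\Q)$ is dense in $\prod_{p\notin S}X_F(\Q_p)$. Letting $\eps\to0$ completes the proof.
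\end{proof}

\appendix

\section{Bounding the Reducible Locus}

In this appendix we prove the estimate used in Proposition \ref{prop:codim}(d). We follow the point counting method of Poonen and Slavov \cite{PS22}, with a sixth moment in place of their variance.

\begin{proposition}\label{prop:irreducible}
Let $m\geq4$. Consider the affine space over $\Q$ of triples $(q_2,q_3,q_4)$ of polynomials in $m$ variables with $\deg q_i\leq i$. The locus where
\[
Y=\{u\in\A^m: 3q_3(u)=q_2(u)^2,\ 27q_4(u)=q_2(u)^3\}
\]
is not geometrically irreducible of dimension $m-2$ has codimension at least $3m-6$.
\end{proposition}

\begin{proof}
Work over $\F_p$ with $p>3$. Fix $q_2$, and choose $q_3,q_4$ uniformly at random. For $u\in\F_p^m$, let $I_u$ be the indicator function of the event $u\in Y$, which has probability $p^{-2}$. We claim that
\begin{equation}\label{eq:sixth}
\E\bigl((\#Y(\F_p)-p^{m-2})^6\bigr)=\sum_{u_1,\dots,u_6}\E\prod_{i=1}^6(I_{u_i}-p^{-2})\ll_m p^{3m-6}.
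\end{equation}

A set of at most six points, no five of them collinear, imposes independent conditions on polynomials of degree at most $3$. Indeed, fix one of the points $u$. List the others as $z_1,z_2,\dots$, so that points on a common line through $u$ are consecutive. Each such line contains at most three of them. So each of the sets $\{z_1,z_4\}$, $\{z_2,z_5\}$, $\{z_3\}$ lies in a hyperplane missing $u$, and the product of the three equations separates $u$ from the other points. The corresponding $I_u$ are therefore independent. A tuple without five distinct collinear points thus contributes zero unless each of its points is repeated. These tuples contribute $O(\sum_{j\leq3}p^{j(m-2)})$ in total.

Suppose next that five distinct $u_i$ lie on a line. If the sixth is off the line, then its event is independent of the others, and the contribution is zero. There are $O(p^{2m+4})$ tuples lying entirely on a line. Any $j$ distinct collinear points lie in $Y$ with probability $p^{-\min(j,4)-\min(j,5)}$. Expanding the product, we see that each such tuple contributes $O(p^{-9})$. Their total contribution is $O(p^{2m-5})$, which proves \eqref{eq:sixth}.

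By Markov's inequality, the proportion of triples over $\F_p$ satisfying
\begin{equation}\label{eq:deviate}
|\#Y(\F_p)-p^{m-2}|>\tfrac12p^{m-2}
\end{equation}
is $O(p^{-(3m-6)})$.

Let $T$ be a geometrically irreducible subvariety of the locus in the proposition, defined over a number field $k$. After shrinking $T$ and enlarging $k$, there is a finite \'etale cover $T'\to T$, with $T'$ geometrically irreducible, over which all geometric components of the fibers $Y$ are defined. Every component has dimension at least $m-2$. So the fibers are empty, or have at least two components, or have a component of larger dimension. Let $p$ be a large prime which splits completely in $k$. By Lang--Weil, the image of $T'(\F_p)$ consists of $\gg p^{\dim T}$ triples, and all of them satisfy \eqref{eq:deviate}. Hence $T$ has codimension at least $3m-6$.
\end{proof}

\end{document}
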